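\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\Sk}{\mathcal S}
\newcommand{\s}{\Sigma}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{\textbf{The skein algebra and the upper bound in the volume conjectures}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the upper bound in the Chen--Yang volume conjecture for the Turaev--Viro invariants of every oriented hyperbolic $3$--manifold which has cusps, geodesic boundary or positive first Betti number. The proof uses the embedding of the skein algebra in the quantum Teichm\"uller space to estimate the state sums of some model manifolds, and carries this estimate to other manifolds through towers of infinite cyclic covers. As a consequence, we obtain the upper bound in the Kashaev--Murakami--Murakami volume conjecture for every link in $S^3$.
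\end{abstract}

\section{Introduction}

The Kauffman bracket skein relation gives rise to two kinds of objects. At a root of unity it produces the TQFTs of \cite{BHMV}, which contain the values of the colored Jones polynomials and the state sums of Turaev and Viro \cite{TV}. Near the classical value of its parameter it produces quantizations of spaces of geometric structures. The skein algebra of a surface deforms the $SL_2(\C)$--character variety \cite{Bu,PS}, and Bonahon and Wong \cite{BW1} embedded it in the quantum Teichm\"uller space. Roger and Yang \cite{RY} enlarged it by arcs, so that Penner's Ptolemy relation for a diagonal exchange becomes a skein relation.

The central question about this picture is whether the invariants of the first kind see the geometry behind the second. For a compact oriented $3$--manifold $M$, let $DM$ be its double, with $DM=M\sqcup -M$ if $M$ is closed. Let $\Vol(M)$ be half the total volume of the hyperbolic pieces in the geometric decomposition of $DM$. This is the usual volume if $M$ is hyperbolic, possibly with cusps or geodesic boundary. For a link exterior it is $v_3$ times the simplicial volume, where $v_3$ is the volume of the regular ideal tetrahedron. The volume conjectures of Kashaev \cite{Ka} and Murakami--Murakami \cite{MM}, and of Chen and Yang \cite{CY}, predict in the hyperbolic case that
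\[\lim_{n\to\infty}\frac{2\pi}{n}\log|\langle L\rangle_n|=\Vol(S^3\setminus L),\qquad
\lim_{\substack{r\to\infty\\ r\text{ odd}}}\frac{2\pi}{r}\log|TV_r(M;e^{\frac{2\pi i}{r}})|=\Vol(M).\]
Here $\langle L\rangle_n$ is the Kashaev invariant of the link $L$ and $TV_r$ is the Turaev--Viro invariant.

These conjectures have been verified for particular manifolds and families, by the asymptotic analysis of explicit sums; see for instance \cite{Oh,DKY,BDKY} and, more recently, \cite{Sh,MWYY,MWY,KMW}. For a general manifold, the known upper bounds are not sharp. Garoufalidis and L\^e \cite{GL} bounded the first growth rate by a multiple of the crossing number. Detcherry and Kalfagianni \cite{DK} bounded the second by a large multiple of the volume. In this paper we prove the upper bound with the conjectured constant.

\begin{theorem}\label{main}
Let $M$ be a compact oriented $3$--manifold, no connected summand of which is a closed hyperbolic rational homology sphere. Then for every integer $s\geq1$,
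\[\limsup_{r\to\infty}\frac{2\pi s}{r}\log\big|TV_r(M;e^{\frac{2\pi i s}{r}})\big|\leq\Vol(M),\]
where $r$ runs over the odd integers prime to $s$.
\end{theorem}

The case $s=1$ is the root of unity of Chen and Yang. The other values of $s$ let us reach the Kashaev invariant by interpolation.

\begin{theorem}\label{kashaev}
For every link $L$ in $S^3$,
\[\limsup_{n\to\infty}\frac{2\pi}{n}\log|\langle L\rangle_n|\leq\Vol(S^3\setminus L).\]
\end{theorem}

The proof uses no saddle point analysis and no geometric ideal triangulation of $M$. It has three steps. First, in the quantum Teichm\"uller space a diagonal exchange multiplies norms by at most about $e^{rv_3/2\pi s}$. Through the skein algebra, this gives an almost sharp bound for the state sums of all pieces of covers of certain model manifolds $W$, built from the figure-eight knot complement. Second, by the Kempf--Ness theorem, a state sum is controlled by the state sums of the deep covers which come from a map to a graph. If a piece of a cover of $M$ maps to $M$ through a graph, an argument of Bowen \cite{Bo} shows that these covers immerse almost isometrically in $W$. Third, we reach such pieces from $M$ by repeatedly taking a long segment of an infinite cyclic cover.

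The third step is inspired by Agol's virtual fibering criterion \cite{Ag}, but it assumes no residual property of the fundamental group. This matters, because a knot with trivial Alexander polynomial has only cyclic solvable covers. The homology that we need is created by cutting the cyclic covers open. The class of spaces which appears is modeled on Linnell's class of groups \cite{Li}; see \cite{FFW} for some one-relator groups treated in a similar spirit. The idea of comparing a hyperbolic manifold with an almost regular one was used for simplicial volumes by L\"oh and Pagliantini \cite{LP}.

We do not prove the lower bounds, so the conjectures themselves remain open. Closed hyperbolic rational homology spheres escape the method because they have no infinite cyclic cover.

\section{Algebraic aspects}

\subsection{State sums of patches}

We fix $s$, let $r$ be a large odd integer prime to $s$, and set
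\[q=e^{\frac{2\pi i s}{r}},\qquad \kappa=\frac{r}{2\pi s}.\]
Let $A$ be the primitive $2r$-th root of unity with $A^2=q$. We write $C_0$ for constants which depend only on $s$.

We use the $SO(3)$ state sum $TV'_r$, which differs from $TV_r$ by a nonzero factor independent of $r$ \cite[Theorem 2.9]{DKY}. Edges are colored by $c\in\{0,2,\dots,r-3\}$ and have weight $[c+1]$. A tetrahedron is weighted by its $6j$--symbol, that is, its tetrahedral coefficient divided by fixed square roots of the theta coefficients of its faces. A vertex has weight $\eta^2$, where $\eta=(q-q^{-1})/\sqrt{-r}$. If $RT_r$ denotes the $SO(3)$ Reshetikhin--Turaev invariant, then by \cite[Section 3.1]{DKY}
\begin{equation}\label{double}
TV'_r(M)=\eta^{-\chi(M)}RT_r(DM).
\end{equation}
In particular $TV'_r=|RT_r|^2$ for closed manifolds.

For $k<r$ the product $\prod_{j=1}^k|q^j-q^{-j}|$ lies between $2^{-r}$ and $2^r$, because it equals $r$ for $k=r-1$. Hence $6j$--symbols have modulus at most $e^{C_0r}$. So do admissible theta coefficients, quantum binomials with entries less than $r$, and their inverses. The weights of edges and vertices have modulus between $r^{-C_0}$ and $r^{C_0}$.

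Triangulations need not be simplicial unless we say so.

\begin{definition}
Let $T$ be a triangulation of a closed connected oriented $3$--manifold $N$. A \emph{patch} $P$ over $T$ is a finite set of copies of tetrahedra of $T$, with some pairs of faces glued as they are in $T$. An edge of $P$ is \emph{interior} if the tetrahedra around it close up and go exactly once around its image in $T$. A tetrahedron is \emph{exposed} if it has a non-interior edge.
\end{definition}

We let $|P|$ be the number of tetrahedra, $\partial P$ the number of exposed ones, and $\deg P$ the largest number lying over one tetrahedron of $T$. The numbers lying over two adjacent tetrahedra differ by at most $\partial P$. Hence
\begin{equation}\label{equi}
\text{each tetrahedron of $T$ has at least $\deg P-|T|\,\partial P$ copies in $P$.}
\end{equation}
The \emph{dual complex} $X(P)$ has a vertex for each tetrahedron, an edge for each gluing and a $2$--cell for each interior edge. It maps to $N$. A cover of $X(P)$ of degree $e$ is the dual complex of a patch, for which $|P|$, $\partial P$ and $\deg P$ are multiplied by $e$.

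Given a coloring $c$ of the non-interior edges, let $Z(P;c)$ be the sum, over the colorings of the interior edges, of the product of the weights of the tetrahedra and of the interior edges. We set
\[\|P\|=\max_c|Z(P;c)|,\qquad g(P)=\limsup_{r\to\infty}\kappa^{-1}\log\|P\|.\]
We use the same notation for a triangulated compact $3$--manifold $K$, whose non-interior edges are those in its boundary. By \cite{TV}, changing the triangulation of $K$ relative to its boundary only changes $\|K\|$ by the vertex weights.

\begin{lemma}\label{cut}
If $P'$ is obtained from $P$ by undoing some gluings and deleting $k$ tetrahedra, then $\log\|P\|\leq\log\|P'\|+C_0rk+C_0|P|\log r$.
\end{lemma}

\begin{proof}
Fix the colors of the interior edges of $P$ which are not interior edges of $P'$. There are at most $r^{6|P|}$ choices. What remains is a state sum of $P'$, multiplied by the weights of these edges and by $k$ $6j$--symbols.
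\end{proof}

\begin{lemma}\label{moves}
Let $T_1$ and $T_2$ be triangulations of $N$. There is a constant $C$ such that every patch $P_1$ over $T_1$ determines a patch $P_2$ over $T_2$ with $\deg P_2\leq\deg P_1$, $\partial P_2\leq C\,\partial P_1$ and
\[\log\|P_1\|\leq\log\|P_2\|+Cr\,\partial P_1+C|P_1|\log r.\]
There is a map $X(P_2)\to X(P_1)$ compatible with the homomorphisms to $\pi_1(N)$, and the construction commutes with passing to finite covers of $X(P_1)$.
\end{lemma}

\begin{proof}
It suffices to treat one Pachner move \cite{Ma}, performed on a ball $B$. Consider the tetrahedra of $P_1$ over $B$, glued along the faces which lie over interior faces of $B$. A component containing a non-exposed tetrahedron is a copy of $B$. We delete the components which are not copies of $B$, and apply Lemma~\ref{cut} with $k\leq\partial P_1$. We then perform the move on each copy of $B$, which changes the state sums only by vertex weights. Interior edges have bounded valence, so $\partial P_2\leq C\,\partial P_1$. The last assertions hold because the dual complex of $B$ is simply connected before and after the move.
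\end{proof}

\subsection{Covers coming from graphs}

Suppose that $X(P)$ maps to a finite connected graph $\Theta$. A finite cover $\Theta'$ of $\Theta$, not necessarily connected, pulls back to a patch $P_{\Theta'}$. The next proposition uses minimal vectors in orbit closures, as is done for tensor networks in \cite{Ac}.

\begin{proposition}\label{KN}
Let $\Theta_0$ be a connected finite cover of $\Theta$. Fix $r$, and suppose that $\|P_{\Theta'}\|\leq B^{[\Theta':\Theta]}$ for every finite cover $\Theta'$ of $\Theta_0$. Then $\|P\|\leq r^CB$, where $C$ depends only on $P$ and its map to $\Theta$.
\end{proposition}

We need two facts about a representation of a connected complex reductive group $G$, with a Hermitian norm invariant under a maximal compact subgroup. By Kempf and Ness \cite{KN}, a vector $u$ has minimal norm in its orbit if and only if the derivative of $h\mapsto\|hu\|^2$ vanishes at the identity. By \cite[Theorem 1.1]{FW}, if $\Pi$ denotes the orthogonal projection onto the invariant vectors, then
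\begin{equation}\label{capacity}
\inf_{h\in G}\|hu\|=\limsup_{n\to\infty}\|\Pi(u^{\otimes n})\|^{1/n}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{KN}]
Fix a coloring $c$ of the non-interior edges. Give each glued face the vector space with basis the triples of colors. Each tetrahedron then defines a tensor, in which we include the weights of some interior edges so that each weight is used once. The contraction of these tensors is $Z(P;c)$.

We may assume that $\Theta$ is a rose and that the vertices of $X(P)$ go to its vertex. Subdivide the edges of $X(P)$, inserting identity tensors, until each goes to the vertex or to a single petal. Let $E_a$ be the tensor product of the spaces over the petal $a$. Then $m=\prod_a\dim E_a\leq r^C$. Contracting everything over the vertex gives one tensor $t\in\bigotimes_a\operatorname{End}(E_a)$. For a finite cover $\Theta'$, put a copy of $t$ at each vertex and contract along the edges. The result $z(\Theta')$ is the state sum of $P_{\Theta'}$ with the lifted coloring.

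The numbers $z(\Theta')$ are invariant under conjugation of $t$ by $\prod_aGL(E_a)$. We may therefore replace $t$ by a vector of minimal Hilbert--Schmidt norm in its orbit closure. Let $d=[\Theta_0:\Theta]$ and $u=t^{\otimes d}$, with one factor for each vertex of $\Theta_0$. Let $G$ be the product of one group $GL(E_a)$ for each edge of $\Theta_0$, acting at the two ends of that edge. The derivative of $\|hu\|^2$ along one factor of $G$ is $\|t\|^{2d-2}$ times the corresponding derivative for $t$, which is zero. So $u$ is minimal in its orbit.

By Schur--Weyl duality, the $G$--invariants in the $n$-th tensor power are spanned by tuples of permutations, one for each edge of $\Theta_0$. Such a tuple is a cover $\Theta'\to\Theta_0$ of degree $n$, and its pairing with $u^{\otimes n}$ is $z(\Theta')$. Now let $x\in\operatorname{End}(E^{\otimes n})$ be in the span of the permutations. Suppose it acts by $x_\lambda$ on the irreducible representation of the symmetric group which has dimension $f_\lambda$ and multiplicity $m_\lambda\geq1$. Since $f_\lambda\leq(\dim E)^n$, the orthogonality relations give
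\[\frac1{n!}\sum_\sigma|\Tr(x\sigma)|^2=\sum_\lambda\frac{m_\lambda^2}{f_\lambda}\|x_\lambda\|^2\geq(\dim E)^{-n}\|x\|^2.\]
The same computation for a product of symmetric groups gives $\|\Pi(u^{\otimes n})\|\leq(m^{1/2}B)^{nd}$. By \eqref{capacity} we get $\|t\|\leq m^{1/2}B$, and so $|Z(P;c)|=|\Tr t|\leq mB$.
\end{proof}

\subsection{The skein algebra and diagonal exchanges}

Let $\s$ be a closed oriented surface with a triangulation $\Delta$ by $d$ triangles. Suppose that the vertices are labeled by $\{1,2,3,4\}$, with three distinct labels on each triangle. Consider a sequence of $\ell$ diagonal exchanges from $\Delta$ to a triangulation $\Delta'$, each performed in a square with four distinct labels. Each exchange layers a tetrahedron on the surface. For colorings $c$ of $\Delta$ and $c'$ of $\Delta'$, let $Z(c,c')$ be the state sum of these $\ell$ tetrahedra, taken over the colors of the edges which are created and later removed.

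\begin{proposition}\label{flips}
We have $\log|Z(c,c')|\leq\kappa v_3\ell+C_0rd+C_0\ell\log r$.
\end{proposition}

The state sum is multiplicative over components, so we assume that $\s$ is connected. Let $\s^\circ$ be the complement of the vertices, and let $\Sk$ be its Kauffman bracket skein algebra at $A$. For each coloring $a$ of the vertices, $\Sk$ acts on the TQFT vector space $V(\s;a)$ of \cite{BHMV}.

A spin structure identifies $\Sk$ with the skein algebra at $-A$, which is a root of unity of order $r$ \cite{Ba}. This identification multiplies a multicurve by a sign which depends only on its class modulo $2$. Let $\omega$ be the $r$-th root of unity with $\omega^{-2}=-A$. We use the following facts.
\begin{enumerate}[(1)]
\item The quantum trace \cite{BW1} embeds $\Sk$ in a quantum torus $\mathcal Z$ with parameter $\omega$. This torus is spanned by the monomials in variables $Z_e^{\pm1}$, one for each edge of $\Delta$, whose exponents have even sum on each triangle. The leading exponent of a multicurve is its vector of intersection numbers with the edges. The embedding is compatible with diagonal exchanges.
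\item Threading the Chebyshev polynomial $T_r$ identifies the ring of functions on the $SL_2(\C)$--character variety of $\s^\circ$ with a central subalgebra $R$ of $\Sk$. On $R$, the quantum trace is the classical expression of trace functions in the square roots $Z_e^r$ of the shear coordinates \cite{BW2}.
\item The algebra $\Sk$ is a finitely generated $R$--module \cite{AF,FKL1}. The ring $R$ is integrally closed, being a ring of invariants of a power of $SL_2(\C)$.
\end{enumerate}

Place the four labels at the vertices of a regular ideal tetrahedron. This defines a pleated surface with trivial monodromy, whose shear coordinates are $w_e=-e^{\pm\pi i/3}$. Note that $|w_e|=|1+w_e|=1$. Let $\X\subset\mathcal Z$ be the Chekhov--Fock algebra, generated by the $X_e=Z_e^2$ and their inverses. Its quotient $\X_\Delta$ by the relations $X_e^r=w_e$ is a finite-dimensional $C^*$--algebra in which the $X_e$ are unitary.

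We call $y\in\Sk$ \emph{even} if it is a combination of multicurves which are null-homologous modulo $2$. Its quantum trace then lies in $\X$, and we write $\|y\|_\Delta$ for its norm in $\X_\Delta$. The rank computation in the next proof is in the spirit of \cite{FKL2}.

\begin{lemma}\label{spectrum}
If $y$ is even, every eigenvalue of $y$ on $V(\s;a)$ has modulus at most $\|y\|_\Delta$.
\end{lemma}

\begin{proof}
Let $R'\supset R$ be the central subalgebra of $\mathcal Z$ spanned by the $r$-th powers of monomials. Then $\mathcal Z$ is free of rank $r^E$ over $R'$, where $E$ is the number of edges. Choose $r^E$ multicurves whose leading exponents represent all the classes of the exponent lattice modulo $r$. By considering leading terms, we see that they are independent over $R'$.

The elements of $\Sk$ of degree at most $k$ form a space of dimension asymptotic to $\alpha k^E$, for some $\alpha>0$. For $R$ the corresponding dimension is asymptotic to $\alpha(k/r)^E$. So the rank of $\Sk$ over $R$ is at most $r^E$. After passing to fraction fields, our multicurves are therefore a basis both of $\Sk$ over $R$ and of $\mathcal Z$ over $R'$.

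Let $p$ be the characteristic polynomial over $R'$ of left multiplication by $y$ on $\mathcal Z$. Its coefficients lie in the fraction field of $R$. By (3) they are integral over $R$, and so they lie in $R$. Moreover $p(y)=0$.

A simple closed curve $\gamma$ acts diagonalizably on $V(\s;a)$, with eigenvalues of the form $-q^j-q^{-j}$. Hence $T_r(\gamma)$ acts by $-2$, and $R$ acts by evaluation at the trivial character. Thus the eigenvalues of $y$ are roots of the specialization of $p$ at that character.

On the other hand, a choice of square roots of the $w_e$ defines a homomorphism $R'\to\C$. The pleated surface has trivial monodromy in $PSL_2(\C)$, so by (2) this homomorphism restricts on $R$ to evaluation at a representation into $\{\pm1\}$. Changing the square roots twists this representation by an arbitrary class in $H^1(\s^\circ;\Z/2)$, so we can make it trivial. The roots of the specialized polynomial are then the spectrum of $y$ in $\mathcal Z\otimes_{R'}\C$. This algebra receives a unital homomorphism from $\X_\Delta$, so the roots lie in the spectrum of $y$ in $\X_\Delta$.
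\end{proof}

Let $y_c\in\Sk$ be the trivalent graph dual to $\Delta$, with its edges colored by the Jones--Wenzl idempotents given by $c$. It is even.

\begin{lemma}\label{graph}
We have $\|y_c\|_\Delta\leq e^{C_0rd}$.
\end{lemma}

\begin{proof}
The quantum trace is computed by thickening each edge to a biangle, and summing over the signs at the points where the strands enter the triangles \cite{BW1}. There are at most $2^{3rd}$ terms. We put the idempotents in the biangles, and the arcs in each triangle at distinct heights. A triangle then contributes zero, or a monomial with a coefficient of modulus one.

The tangle in a biangle is an idempotent composed with two braids, which adjust the heights. The idempotent absorbs these braids up to a scalar of modulus one. The nonzero matrix entries of the $k$-th idempotent on $(\C^2)^{\otimes k}$ are inverses of quantum binomials, again up to scalars of modulus one \cite{FrK}. So each term is a unitary monomial times a coefficient of modulus at most $e^{C_0rd}$.
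\end{proof}

\begin{lemma}\label{oneflip}
Suppose that $\Delta'$ is obtained from $\Delta$ by one diagonal exchange, in a square with four distinct labels. Then $\|y\|_\Delta\leq r^{C_0}e^{\kappa v_3}\|y\|_{\Delta'}$ for every even $y$.
\end{lemma}

\begin{proof}
Let $e$ be the diagonal, and let $\zeta=\omega^4=q^{-1}$. The two quantum traces of $y$ are related by the Chekhov--Fock coordinate change $\Phi$. It sends $X'_e$ to $X_e^{-1}$. It sends the sides $X'_f$ of the square alternately to
\[(1+\zeta X_e)X_f\qquad\text{and}\qquad(1+\zeta X_e^{-1})^{-1}X_f,\]
where $X_fX_e=\zeta^{2}X_eX_f$ in the first case and $X_fX_e=\zeta^{-2}X_eX_f$ in the second. It fixes the other variables. On $r$-th powers it is the classical coordinate change \cite{BL}. Since $w_e\neq-1$, it induces an isomorphism $\X_{\Delta'}\to\X_\Delta$.

Choose $u$ with $u^r=1+w_e$, so that $|u|=1$. There is a nowhere vanishing function $\Psi$ on the $r$-th roots of $w_e$ such that
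\[\Psi(x)/\Psi(\zeta^2x)=(1+\zeta x)/u,\]
because the product of the right-hand sides over all $x$ is $1$. The formulas above show that $y\mapsto\Psi(X_e)^{-1}\Phi(y)\Psi(X_e)$ sends each generator to a monomial with a coefficient of modulus one. It is therefore a $*$--isomorphism, and hence an isometry. So the norm of $\Phi$ is at most $\max|\Psi|/\min|\Psi|$.

The logarithm of this ratio is a sum of at most $r$ values of $\log|1-e^{i\theta}|$, with $\theta$ in an arithmetic progression of step $4\pi s/r$. These $\theta$ satisfy $e^{ir\theta}=e^{\pm\pi i/3}$, so they stay at distance at least $\pi/3r$ from $2\pi\Z$. Compare the sum with the integral on each interval of monotonicity. Up to an error $C_0\log r$, it is $r/4\pi s$ times an integral of $\log|1-e^{i\theta}|$ over an interval. A primitive of this function is $-2\Lambda(\theta/2)$, where $\Lambda$ is the Lobachevsky function, and $\max|\Lambda|=\Lambda(\pi/6)=v_3/2$. So the integral is at most $2v_3$.
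\end{proof}

\begin{proof}[Proof of Proposition~\ref{flips}]
Let $H$ be the handlebody obtained by thickening $\s^\circ$. The graphs $y_c$ form an orthogonal basis of the TQFT vector space of $\partial H$, and so do the graphs $y'_{c'}$ dual to $\Delta'$. Their self-pairings are products of theta coefficients, inverses of edge weights and powers of $\eta$ \cite[Theorem 4.11]{BHMV}. By the recoupling formula, $Z(c,c')$ is the coefficient of $y'_{c'}$ in $y_c$, up to edge weights and square roots of theta coefficients of $\Delta$ and $\Delta'$. Hence
\[|Z(c,c')|\leq e^{C_0rd}\,|\langle y_c,y'_{c'}\rangle|.\]

The double of $H$ is a Dehn filling of $\s^\circ\times S^1$. So the pairing is a linear combination of the traces of $y_cy'_{c'}$ on the spaces $V(\s;a)$, with coefficients of modulus at most one. These spaces have total dimension at most $r^{C_0d}$. By Lemma~\ref{spectrum}, the pairing is at most $r^{C_0d}\|y_c\|_\Delta\|y'_{c'}\|_\Delta$. We apply Lemma~\ref{oneflip} $\ell$ times to $y'_{c'}$, and then Lemma~\ref{graph} to both graphs.
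\end{proof}

\section{Topological aspects}

\subsection{Towers of infinite cyclic covers}

In this section $N$ is a closed, connected, oriented, irreducible $3$--manifold with $b_1(N)>0$. In particular it is aspherical. A \emph{complex} is a finite CW complex, not necessarily connected, with a map to $N$. Maps of complexes commute up to homotopy with the maps to $N$. For $\xi\in H^1(X;\Z)$, we let $X_\xi$ be the associated cover with deck group $\Z$.

\begin{definition}\label{classU}
Let $\U_0$ be the class of complexes whose map to $N$ factors up to homotopy through a finite graph. Let $\U$ be the smallest class which contains $\U_0$ and has the following property: if there is a class $\xi\in H^1(X;\Z)$ such that all finite subcomplexes of $X_\xi$ are in $\U$, then $X$ is in $\U$.
\end{definition}

\begin{theorem}\label{unwind}
Every complex is in $\U$.
\end{theorem}

The minimality of $\U$ gives a principle of induction, which we call induction over $\U$. By iterating the definition, we also see that $X\in\U$ as soon as all finite subcomplexes of some cover of $X$ with deck group $\Z^k$ are in $\U$.

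\begin{lemma}\label{basic}
\begin{enumerate}[(a)]
\item If $X'\to X$ is a map of complexes and $X\in\U$, then $X'\in\U$.
\item The class $\U$ is closed under finite disjoint unions.
\item The class $\U$ is closed under attaching finitely many cells of dimension at most one.
\end{enumerate}
\end{lemma}

\begin{proof}
All three statements hold for $\U_0$, and we use induction over $\U$. For (a), pull back $\xi$. For (c), extend $\xi$ over the new cells. For (b), use induction on each summand in turn and extend $\xi$ by zero. A finite subcomplex of the cover meets several copies of the other summand; map them to a single copy and apply (a).
\end{proof}

\subsection{An attaching criterion}

We call a pair of complexes $(G,J)$ \emph{harmless} if $Y\cup_JG\in\U$ whenever $G$ is attached along $J$ to a complex $Y\in\U$. A succession of harmless attachments is harmless. By Lemma~\ref{basic}, the pair $(G,J)$ is harmless if $G$ deformation retracts onto the union of $J$ and a graph.

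\begin{proposition}\label{criterion}
Let $G$ be a connected complex, and let $J$ be a subcomplex with components $J_1,\dots,J_k$, where $k\geq0$. Suppose that:
\begin{enumerate}[(1)]
\item each $J_j$ contains a loop which is essential in $N$;
\item $b_1(G)\geq b_1(J)-k+1$;
\item for each nonzero $\theta\in H^1(G;\Z)$, the cover $G_\theta$ is exhausted by finite subcomplexes $G'$ such that $(G',G'\cap J_\theta)$ is harmless, where $J_\theta$ is the preimage of $J$.
\end{enumerate}
Then $(G,J)$ is harmless.
\end{proposition}

The aim is to unwrap $G$ in a cyclic cover, so that (3) applies. The difficulty is that a class on $G$ need not extend over $Y$. We consider complexes obtained from $Y$ by attaching finitely many copies of $G$ along $J$. We call these copies \emph{blocks}, and the copies of the $J_j$ their \emph{ends}. An end is \emph{detected} in $Y$ if some class in $H^1(Y;\Z)$ pulls back nontrivially to it. If several ends are detected, a generic class detects all of them.

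\begin{lemma}\label{scaling}
Let $X$ be obtained by attaching blocks to $Y\in\U$. If all the ends are detected in $Y$, then $X\in\U$.
\end{lemma}

\begin{proof}
Let $\xi\in H^1(Y;\Z)$ detect all the ends. For a given block, the restrictions of $\xi$ to its ends span a subspace of dimension $k$ in $H^1(J;\Q)$. By (2), the preimage of this subspace in $H^1(G;\Q)$ is nonzero. Let $B$ be the disjoint union of the blocks. We obtain $\theta\in H^1(B;\Z)$, nonzero on every block, whose restriction to each end $j$ is $\sigma_j\xi$ for some $\sigma_j\in\Q$.

Let $\mathcal E$ be the set of ends. Form the cover of $X$ with deck group $\Z^{\mathcal E}$ which is made of copies $Y_u$ and $B_u$, for $u\in\Z^{\mathcal E}$, with the end $j$ of $B_u$ attached to $Y_{u+e_j}$. Here $e_j$ is a basis vector. Define the \emph{scale} and the \emph{level} of $u$ by
\[\sigma(u)=\prod_{\sigma_j\neq0}\sigma_j^{u_j},\qquad h(u)=\sum_{\sigma_j=0}u_j.\]
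It suffices to show that every subcomplex $Z$ which is a finite union of the $Y_u$ and $B_u$ is in $\U$. We use induction on the number of levels occurring in $Z$.

Let $n$ be the lowest level, and let $Z^-$ be obtained from $Z$ by removing the blocks of level $n$. Then $Z^-$ is the disjoint union of some copies of $Y$ and of the part of $Z$ of level greater than $n$. So $Z^-\in\U$.

Put the class $\sigma(u)\xi$ on each $Y_u$ of level $n$, the class $\sigma(u)\theta$ on each $B_u$ of level $n$, and the zero class on the rest. These classes agree on each end $j$ of a block of level $n$. Indeed, if $\sigma_j\neq0$ then $u+e_j$ has level $n$ and scale $\sigma(u)\sigma_j$, while if $\sigma_j=0$ it has level $n+1$. After clearing denominators, the Mayer--Vietoris sequence gives a class in $H^1(Z;\Z)$ which is nonzero on every block of level $n$.

By (3), the associated cover of $Z$ is exhausted by complexes obtained by harmless attachments from finite subcomplexes of the preimage of $Z^-$. These are in $\U$ by Lemma~\ref{basic}(a). So $Z\in\U$.
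\end{proof}

\begin{lemma}\label{waiting}
Let $X$ be obtained by attaching blocks to $Y=Y'\sqcup Y''$, where $Y',Y''\in\U$. If all the ends attached to $Y''$ are detected in $Y''$, then $X\in\U$.
\end{lemma}

\begin{proof}
Let $\xi\in H^1(Y';\Z)$. We first prove the following reduction.
\begin{quote}
$(*)$ Suppose that the lemma holds, with $Y''$ arbitrary, whenever $Y'$ is replaced by a finite subcomplex of $Y'_\xi$ and the ends attached to it are lifts of ends of $X$ on which $\xi$ vanishes. Then $X\in\U$.
\end{quote}
Extend $\xi$ to $Y$ so that it detects all the ends in $Y''$. Call an end \emph{ready} if $\xi$ is nonzero on it. Let $B$ be the union of the blocks. Form the infinite cyclic cover of $X$ made of copies $Y_n$ and $B_n$, in which the ready ends of $B_n$ are attached to $Y_{n+1}$ and its other ends to $Y_n$. For $n\leq D$ put
\[Z_n=Y_n\cup B_n\cup Y_{n+1}\cup\dots\cup B_{D-1}\cup Y_D.\]
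These complexes exhaust the cover, so it suffices to show that they are in $\U$. We fix $D$ and use descending induction on $n$, starting from $Z_D=Y$.

In $Z_n$, the class $\xi$ vanishes on all the ends attached to $Y_n$. So it extends from $Y_n$ to a class $\xi_n$ on $Z_n$ which is zero on $B_n$ and on $Z_{n+1}$. The associated cover is the union of $Y'_\xi$, of $Y''_\xi$, and of copies of $B_n$ and $Z_{n+1}$.

Every finite subcomplex of this cover lies in a complex obtained by attaching blocks to $\widehat Y'\sqcup\widehat Y''$. Here $\widehat Y'$ is a finite subcomplex of $Y'_\xi$, and $\widehat Y''$ consists of a finite subcomplex of $Y''_\xi$ and finitely many copies of $Z_{n+1}$. We have $\widehat Y''\in\U$ by induction and Lemma~\ref{basic}. The ends attached to $\widehat Y''$ are the ready ones, and they are detected by the copies of $\xi_{n+1}$. So the hypothesis of $(*)$ applies, and $Z_n\in\U$. This proves $(*)$.

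We now use induction over $\U$ on $Y'$. The inductive step is $(*)$, so it remains to treat $Y'\in\U_0$. Let $Y'\to\Theta\to N$ be a factorization through a finite graph. By (1), each end attached to $Y'$ contains a loop whose image is homotopic to an immersed circuit in $\Theta$. Fix such circuits, and define the \emph{excess} of a circuit to be its length minus the number of distinct vertices it visits. We use induction on the largest excess. If no end is attached to $Y'$, we apply Lemma~\ref{scaling}.

Otherwise let $\xi$ come from a class on $\Theta$ which is nonzero on every embedded circuit. If $\xi$ vanishes on an end, the chosen circuit lifts to closed circuits in $\Theta_\xi$. It has a subpath which is an embedded circuit, and this subpath does not lift to a closed path. So the lifts have smaller excess. The hypothesis of $(*)$ therefore holds by induction, or by Lemma~\ref{scaling} if $\xi$ vanishes on no end.
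\end{proof}

\begin{proof}[Proof of Proposition~\ref{criterion}]
Take $Y''=\emptyset$ in Lemma~\ref{waiting}.
\end{proof}

\subsection{Sutured manifolds}

We regard sutures as curves, so that the boundary of a sutured manifold $G$ is $R_+\cup R_-$. If $G$ is taut, then it is irreducible, the surfaces $R_\pm$ are incompressible, and $\chi(R_+)=\chi(R_-)=\chi(G)$. We use the two results behind the existence of sutured hierarchies. For the first see \cite[Theorem 2.6]{Sc}, and the account in \cite{La}. For the second see \cite[Section 4]{Ga}, and also \cite[Theorem 4.17]{Sc} and \cite[Theorem 3.5]{FK}.

\begin{theorem}[Gabai, Scharlemann]\label{sutured}
\begin{enumerate}[(1)]
\item Let $G$ be a connected taut sutured manifold, or let $G=N$. Every nonzero class in $H^1(G;\Z)$ is dual to an incompressible surface $S$, no boundary curve of which bounds a disk in $R_\pm$, such that the decomposition along $S$ is taut and each of its components has $R_+$ and $R_-$ nonempty.
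\item Connected taut sutured manifolds have a complexity, with values in a well-ordered set, with the following property. Each of them can be decomposed along product disks and incompressible product annuli into products and \emph{reduced} pieces of no greater complexity. If a reduced piece is not a product and is decomposed as in \emph{(1)}, all the resulting components have smaller complexity.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{surface}
Let $S$ be a compact connected orientable surface which is $\pi_1$--injective in $N$, and let $J$ be a union of arcs and circles in $\partial S$. If $J=\partial S$, assume that $S$ is not a disk or a sphere. Then $(S,J)$ is harmless.
\end{lemma}

\begin{proof}
If $J\neq\partial S$, then $S$ deformation retracts onto the union of $J$ and a graph. If $J=\partial S$, we apply Proposition~\ref{criterion}. Condition (1) is clear, and (2) reads $b_1(S)\geq1$. For $\theta\neq0$ the components of $S_\theta$ are noncompact, so (3) follows from the first case.
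\end{proof}

\begin{proof}[Proof of Theorem~\ref{unwind}]
We claim that $(G,R_+)$ is harmless for every connected taut sutured manifold $G$ which is $\pi_1$--injective in $N$ and has $R_-\neq\emptyset$. We use induction on the complexity.

The claim is clear for products. If $G'$ is obtained from $G$ by decomposing along product disks and annuli, then $G$ deformation retracts onto $R_+\cup G'$, and $R_+\cap G'=R_+(G')$. So we may assume that $G$ is reduced and not a product. We check the conditions of Proposition~\ref{criterion} with $J=R_+$.

No component of $R_+$ is a disk or a sphere, since $G$ would then be a product ball. This gives (1). Since $R_-\neq\emptyset$, the closed components of $R_+$ are independent in $H_2(G;\Q)$. If $R_+$ has $k$ components, we get
\[b_1(G)-1=b_2(G)-\chi(G)\geq b_2(R_+)-\chi(R_+)=b_1(R_+)-k,\]
which is (2).

For (3), let $S$ be dual to $\theta$ as in Theorem~\ref{sutured}, and let $G'$ be the result of the decomposition. The cover $G_\theta$ is a union of copies $G'_i$ of $G'$. We number them so that the copy $S_{i+1}=G'_i\cap G'_{i+1}$ of $S$ lies in $R_+(G'_i)$. Then $R_+(G'_i)$ is the union of $S_{i+1}$ and $G'_i\cap J_\theta$. So the segment $G'_{-D}\cup\dots\cup G'_D$ can be built from its intersection with $J_\theta$ as follows. First attach $S_{D+1}$, which is harmless by Lemma~\ref{surface}. Then attach $G'_D,G'_{D-1},\dots,G'_{-D}$ in this order. Each is attached along its surface $R_+$, which is harmless by induction. This proves the claim.

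The same description of the cyclic covers gives condition (3) for the pair $(N,\emptyset)$, and condition (2) for this pair is $b_1(N)\geq1$. Hence $N\in\U$, and the theorem follows from Lemma~\ref{basic}(a).
\end{proof}

\section{Relationship with hyperbolic volume}

Throughout this section we fix $0<\varepsilon<1$. Constants may depend on $s$ and $\varepsilon$.

\subsection{The model manifolds}

\begin{proposition}\label{model}
There is a closed hyperbolic $3$--manifold $W$, with a simplicial triangulation $T_W$ by geodesic tetrahedra of diameter at most $1$, and a constant $C_W$, such that every patch $Q$ over $T_W$ satisfies
\[\log\|Q\|\leq(1+\varepsilon)\kappa\Vol(Q)+C_Wr\,\partial Q+C_W|Q|\log r.\]
Here $\Vol(Q)$ is the total volume of the tetrahedra of $Q$.
\end{proposition}

\begin{proof}
The figure-eight knot complement has volume $2v_3$. It fibers with fiber $(\R^2\setminus\Z^2)/\Z^2$, and its monodromy is realized by two diagonal exchanges. Take a characteristic finite cover of the fiber, of degree $d$, which factors through $(\R^2\setminus\Z^2)/2\Z^2$ and has large ramification index at the punctures. Fill in the punctures to get a closed surface $\s$ with $2d$ triangles, and label its vertices by $\Z^2/2\Z^2$. Every exchange takes place in a fundamental parallelogram of $\Z^2$, so its lifts have four distinct labels.

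Lift the monodromy to $\s$, and take a power $m$ of the lift which fixes all the vertices. Let $W$ be its mapping torus. It is a Dehn filling of a hyperbolic manifold of volume $2dmv_3$. The filling slopes have length at least a fixed multiple of the ramification index, independently of $m$. By \cite[Theorem 1.1]{FKP}, a filling along slopes of length at least $l>2\pi$ is hyperbolic and retains at least the fraction $(1-4\pi^2/l^2)^{3/2}$ of the volume. So we may assume that $2dmv_3\leq(1+\varepsilon/2)\Vol(W)$.

We first use another triangulation of $W$. Triangulate $\s\times[0,1]$ with $6d$ tetrahedra, put $2m$ layers of $d$ tetrahedra on top of it, and close up. Let $Q$ be a patch over this triangulation. We call a face of $Q$ \emph{initial} if it lies over $\s\times\{1\}$. Define recursively a tetrahedron over the layers to be \emph{good} if it is not exposed, and each of its two lower faces is initial or is glued to a good tetrahedron. A tetrahedron over the layers which is not good is within $2m$ steps of an exposed one. So all but $6d\deg Q+C\,\partial Q$ tetrahedra of $Q$ are good, where $C$ depends on $m$.

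Glue the initial faces of the good tetrahedra along the edges that they share in $Q$, and double the resulting surface along its boundary. This gives a closed labeled surface with at most $4d\deg Q$ triangles. The bottom edge of a good tetrahedron is interior, and all the tetrahedra around it which lie over the layers are good. Hence the good tetrahedra, taken layer by layer, form a sequence of at most $2dm\deg Q$ diagonal exchanges on this surface.

Fix the colors of all the edges of $Q$ except those which are created and removed in this sequence. As in Lemma~\ref{cut}, Proposition~\ref{flips} gives
\[\log\|Q\|\leq(2dm\,v_3\kappa+C_0rd)\deg Q+Cr\,\partial Q+C\deg Q\log r.\]
Since $C_0$ depends only on $s$, we can choose $m$ so large that the first term is at most $(1+\varepsilon)\kappa\Vol(W)\deg Q$. By Lemma~\ref{moves}, the resulting inequality holds with another constant $C$ over any triangulation of $W$, in particular over a geodesic one $T_W$. Finally $\Vol(W)\deg Q\leq\Vol(Q)+C\,\partial Q$ by \eqref{equi}.
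\end{proof}

From now on $W$ is fixed, and $C_W$ denotes constants which depend only on $s$ and $T_W$.

\subsection{Patches which factor through a graph}

Let $K$ be a compact $3$--manifold with a simplicial triangulation, and with an immersion in an oriented complete hyperbolic $3$--manifold $M'$. Suppose that the tetrahedra are geodesic and have diameter at most $1$ in the induced metric. Let $\Vol(K)$ be their total volume, and let $b(K)$ be the number of them within distance $2$ of the boundary. The first half of the next proof is Bowen's perturbation argument \cite{Bo}.

\begin{lemma}\label{transfer}
Suppose that $K\to M'$ factors up to homotopy through a finite connected graph $\Theta$. Then $\Theta$ has a connected finite cover $\Theta_0$ such that, for every finite cover $\Theta'$ of $\Theta_0$ and every $r$,
\[\frac{\log\|K_{\Theta'}\|}{[\Theta':\Theta]}\leq(1+\varepsilon)^2\kappa\Vol(K)+C_Wr\,b(K)+C_W|K|\log r.\]
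\end{lemma}

\begin{proof}
Let $F=\pi_1(\Theta)$ and $G=PSL_2(\C)$, and let $\Gamma\subset G$ be the group of $W$. Let $\widehat K$ be the cover of $K$ with deck group $F$. We have a developing map $\operatorname{dev}\colon\widehat K\to\mathbb H^3$, equivariant for a homomorphism $\rho\colon F\to G$.

Partition the compact space $\Gamma\backslash G$ into finitely many Borel sets $U_i$, $i\in I$, of equal measure and small diameter. Choose $g_i\in G$ over a point of $U_i$. Right translations preserve the measure. So by Hall's marriage theorem, for each free generator $f$ of $F$ there is a permutation $i\mapsto if$ of $I$ such that $U_i\rho(f)$ meets $U_{if}$. Then $g_i\rho(f)$ is close to $\gamma(i,f)g_{if}$ for some $\gamma(i,f)\in\Gamma$.

Since $F$ is free, these data extend to a right action of $F$ on $I$ and to a cocycle, $\gamma(i,ff')=\gamma(i,f)\gamma(if,f')$. If the partition is fine enough, $g_i\rho(f)$ is as close as we like to $\gamma(i,f)g_{if}$ for all $f$ in any given finite set. We now replace $I$ by one of its orbits, and let $\Theta_0$ be the corresponding cover. Thus $K_{\Theta_0}$ is the quotient of $I\times\widehat K$ by $(i,fx)\sim(if,x)$.

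Choose representatives $v$ for the $F$--orbits of vertices of $\widehat K$, and send the vertex $(i,fv)$ to $\gamma(i,f)g_{if}\operatorname{dev}(v)$. This assignment is equivariant for the cocycle. On any given finite part of $\{i\}\times\widehat K$ it is close to $g_i\circ\operatorname{dev}$. So, for a fine partition, it extends by geodesic tetrahedra to an immersion $K_{\Theta_0}\to W$. We may assume that the new metric is so close to the old one that volumes change by a factor at most $1+\varepsilon$, and lengths by a factor at most $2$.

Let $K'=K_{\Theta'}$ with this new metric, and let $e=[\Theta':\Theta]$. Let $Q_0$ be the union of all the lifts of tetrahedra of $T_W$ to the interior of $K'$. It contains every point at distance more than $1$ from the boundary. The preimage of $T_W$ cuts each tetrahedron of $K'$ into at most $C_W$ convex cells, each with a bounded number of faces. So the closure of $K'\setminus Q_0$ is a union of at most $C_We\,b(K)$ such cells.

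We subdivide these cells barycentrically. We extend the subdivision over $Q_0$ by coning off, in order of increasing dimension, each remaining simplex which has a subdivided face. We then restore the original triangulation of the boundary by adding a triangulated collar. The result is a triangulation of $K'$, unchanged on the boundary, with at most $C_We|K|$ tetrahedra. All but $C_We\,b(K)$ of them form a patch $Q$ over $T_W$, with
\[\partial Q\leq C_We\,b(K),\qquad\Vol(Q)\leq(1+\varepsilon)e\Vol(K).\]
The lemma follows from the invariance of the state sum, Lemma~\ref{cut} and Proposition~\ref{model}.
\end{proof}

To use this lemma in the presence of cusps, we need their boundary to be small.

\begin{lemma}\label{cusp}
Let $M$ be an oriented cusped hyperbolic $3$--manifold, and let $\delta>0$. There is a finite cover $M'$, of some degree $m$, with a compact core triangulated simplicially by geodesic tetrahedra of diameter at most $1$, at most $\delta m$ of which are within distance $3$ of the boundary.
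\end{lemma}

\begin{proof}
In each cusp of $M$ fix a product region between two polyhedral tori at distance more than $5$ from each other, and triangulate it by small geodesic tetrahedra. For every large prime $p$ there is a finite cover $M'$ in which each cusp lattice is $p$ times the one below it \cite[Lemma 4.1]{He}. There are $m/p^2$ cusps of $M'$ over each cusp of $M$. The dilation by $p$ of the upper half-space embeds a copy of our region isometrically in each of them.

Take the core bounded by the outer tori of these copies, and extend their triangulation over it. Only the tetrahedra which meet the inner tori need to be subdivided. So the number of tetrahedra near the boundary is $O(m/p^2)$.
\end{proof}

For the rest of this subsection and the beginning of the next, $N$ is one of the following manifolds. Either $N$ is closed and hyperbolic with $b_1(N)>0$, or $N=DM$ for a cusped hyperbolic manifold $M$. In the second case $N$ is irreducible, and $b_1(N)>0$ because $N$ retracts onto $M$. We put $V=\Vol(N)$ and fix a triangulation $T$ of $N$.

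\begin{proposition}\label{free}
There is a constant $C$ such that every patch $P$ over $T$ with $X(P)\in\U_0$ satisfies
\begin{equation}\label{goal}
g(P)\leq\big((1+\varepsilon)^2V+\varepsilon\big)\deg P+C\,\partial P.
\end{equation}
\end{proposition}

\begin{proof}
If $N=DM$, apply Lemma~\ref{cusp} with a number $\delta$ to be chosen below. Let $N'$ be the double of the core, with the doubled triangulation. It covers $N$ with degree $m$, and it folds onto the core of $M'$ along the doubling tori. If $N$ is hyperbolic, take $N'=M'=N$ and $m=1$, with a fine geodesic triangulation and no tori.

Let $T'$ be the barycentric subdivision of this triangulation of $N'$. At most $48\delta m$ of its tetrahedra are within distance $3$ of the tori. A \emph{brick} is the closed star in $T'$ of an original vertex which is not on the tori. Bricks are dual cells, so any union of them is a $3$--manifold. Below, $C$ denotes constants which may depend on $T$ and $T'$ but not on $P$.

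Let $X(P)\to\Theta\to N$ be a factorization through a finite graph, which we may take connected. Choose a connected cover $\Theta_1$, of degree $e$, whose map to $N$ lifts to $N'$. Then $P_1=P_{\Theta_1}$ is a patch over the lift of $T$ to $N'$. As such, by \eqref{equi}, it satisfies
\[\deg P_1\leq e\big(m^{-1}\deg P+C\,\partial P\big).\]
Let $P_2$ be the patch over $T'$ given by Lemma~\ref{moves}.

Call a vertex of $P_2$ \emph{interior} if it lies on no exposed tetrahedron. Its link is then a connected cover of a sphere, so its star maps isomorphically to a star of $T'$. Let $K$ be the union of those copies of bricks in $P_2$ all of whose vertices are interior. It is a compact $3$--manifold immersed in $M'$, and the immersion factors up to homotopy through $\Theta_1$. Moreover
\[\Vol(K)\leq mV\deg P_2\leq e\big(V\deg P+C\,\partial P\big).\]

Consider a tetrahedron of $P_2$ which is not in $K$, or is within distance $2$ of the boundary of $K$. Either it lies over a tetrahedron within distance $3$ of the tori, or it is within a bounded number of steps of an exposed tetrahedron. So there are at most $e(48\delta\deg P+C\,\partial P)$ such tetrahedra.

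Let $\Theta_0\to\Theta_1$ be given by Lemma~\ref{transfer}, and let $\Theta'$ be any finite cover of $\Theta_0$. The passage from $P_1$ to $P_2$ and then to $K$ commutes with pulling back to $\Theta'$. So Lemmas~\ref{moves}, \ref{cut} and \ref{transfer} give
\[\frac{\log\|P_{\Theta'}\|}{[\Theta':\Theta]}\leq\big((1+\varepsilon)^2\kappa V+C_W\delta r\big)\deg P+Cr\,\partial P+C|P|\log r.\]
The constant $C_W$ does not depend on $\delta$, so we may choose $\delta$ with $C_W\delta r\leq\varepsilon\kappa$. Proposition~\ref{KN} now gives \eqref{goal}.
\end{proof}

\subsection{The upper bound for the Turaev--Viro invariants}

\begin{theorem}\label{allpatches}
Inequality \eqref{goal} holds, with the same constant $C$, for every patch $P$ over $T$.
\end{theorem}

\begin{proof}
By Theorem~\ref{unwind} we may use induction over $\U$, starting from Proposition~\ref{free}. So let $\xi\in H^1(X(P);\Z)$, and suppose that \eqref{goal} holds for every patch whose dual complex is a finite subcomplex of $X(P)_\xi$.

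A cellular cocycle representing $\xi$ indexes the lifts of each tetrahedron by $\Z$. Let $P_D$ be the patch formed by the lifts with index in $\{0,\dots,D-1\}$. Then
\[\deg P_D=D\deg P,\qquad\partial P_D\leq D\,\partial P+C',\]
where $C'$ does not depend on $D$.

Represent $\xi$ by a map to a circle $\Theta$, and let $\Theta_0$ be its connected cover of degree $D$. If $\Theta'$ covers $\Theta_0$ with degree $n$, then $P_{\Theta'}$ can be unglued into $n$ copies of $P_D$. By Lemma~\ref{cut},
\[\|P_{\Theta'}\|\leq\big(r^{C_0|P|}\,\|P_D\|^{1/D}\big)^{nD}.\]
Proposition~\ref{KN} gives $g(P)\leq g(P_D)/D$. We apply \eqref{goal} to $P_D$ and let $D$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $P=T$ in Theorem~\ref{allpatches}, so that $\deg P=1$ and $\partial P=0$, and let $\varepsilon$ tend to $0$. This proves the theorem for the manifolds $N$ considered above. By \eqref{double}, $|TV'_r(M)|^2$ and $TV'_r(DM)$ agree up to a power of $\eta$. So the statement for a manifold with boundary is equivalent to the statement for its double. In particular it holds for cusped hyperbolic manifolds.

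Now let $M$ be general. Every prime summand of $DM$ is, up to orientation, a closed summand of $M$, or $S^2\times S^1$, or the double of an irreducible manifold with nonempty incompressible boundary other than a ball. The last two have positive first Betti number. Since $RT_r$ is multiplicative under connected sum up to a power of $\eta$, it remains to treat a closed prime manifold $N$ which is not hyperbolic.

By geometrization, $N$ can be cut along tori into pieces $M_i$, each of which is a cusped hyperbolic manifold, a solid torus, or the product of a pair of pants with a circle. The TQFT vector space of the torus has dimension less than $r$, and its Hermitian form is positive definite \cite{BHMV}. The invariant $RT_r(N)$ is a contraction of the vectors of the $M_i$ along unitary identifications. By \eqref{double}, the squared norm of the vector of $M_i$ is $TV'_r(M_i)$. Therefore
\[TV'_r(N)\leq r^C\prod_iTV'_r(M_i).\]
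For the last two kinds of pieces, $TV'_r(M_i)$ is the dimension of the TQFT vector space of a surface of genus $0$ or $2$, which is at most $r^3$. The bound for the cusped pieces completes the proof.
\end{proof}

\appendix
\section{The Kashaev invariant: an interpolation argument}

We deduce Theorem~\ref{kashaev} from Theorem~\ref{main}. Let $J_n(t)$ be the colored Jones polynomial of $L$, with every component carrying the $n$--dimensional representation, normalized to be $1$ on the unknot. Put $f_n(\tau)=J_n(e^{2\pi i/\tau})$ and $V=\Vol(S^3\setminus L)$. By \cite{MM} we have $|\langle L\rangle_n|=|f_n(n)|$.

The $R$--matrix state sum shows that $J_n$ is a Laurent polynomial in $t^{1/2}$ of degree $O(n^2)$, and that the sum of the absolute values of its coefficients grows at most exponentially in $n$ (see \cite{GL}). So there is a constant $C_L$, depending only on $L$, such that $|f_n(\tau)|\leq C_L^n$ on the disk $|\tau-n|\leq n/2$.

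Let $s\geq4$ be a power of $2$ such that $C_L(4/s)^2\leq1$. Consider the $2n$ points
\[\tau_j=n+\frac{j}{2s},\qquad j\text{ odd},\quad|j|<2n.\]
Then $r=2s\tau_j$ is odd, prime to $s$ and greater than $2n$, and $e^{2\pi i/\tau_j}=q^2$ for $q=e^{2\pi is/r}$.

By \cite[Theorem 1.1]{DKY}, $TV_r(S^3\setminus L;q)$ is a fixed positive multiple of $\eta^2$ times the sum of the squared moduli of the unnormalized colored Jones polynomials at $t=q^2$, over all colors of dimension at most $(r-1)/2$. One term of this sum is $|[n]f_n(\tau_j)|^2$, and $|[n]|\geq1/r$. A link exterior satisfies the hypothesis of Theorem~\ref{main}, and here $\kappa=\tau_j/\pi$. Hence, uniformly in $j$,
\begin{equation}\label{nodes}
\log|f_n(\tau_j)|\leq\frac{n}{2\pi}\Big(1+\frac1s\Big)\big(V+o(1)\big).
\end{equation}

Let $p_n$ be the polynomial of degree less than $2n$ which agrees with $f_n$ at the $\tau_j$. On the circle $|\tau-n|=n/2$ we have $|\tau-\tau_j|\geq n/4$, while $|n-\tau_j|\leq n/s$. By Hermite's formula for the remainder,
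\[|f_n(n)-p_n(n)|=\Big|\frac1{2\pi i}\oint\frac{f_n(\tau)}{\tau-n}\prod_j\frac{n-\tau_j}{\tau-\tau_j}\,d\tau\Big|\leq C_L^n\Big(\frac4s\Big)^{2n}\leq1.\]
In Lagrange's formula for $p_n(n)$, the coefficient of $f_n(\tau_j)$ is $\prod_{k\neq j}k/(k-j)$. Its modulus is at most
\[\frac{((2n-1)!!)^2}{2^{2n-1}\,n!\,(n-1)!}\leq1.\]
Therefore $|f_n(n)|\leq1+2n\max_j|f_n(\tau_j)|$. By \eqref{nodes},
\[\limsup_{n\to\infty}\frac{2\pi}{n}\log|\langle L\rangle_n|\leq\Big(1+\frac1s\Big)V.\]
Letting $s$ tend to infinity proves Theorem~\ref{kashaev}.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AF} N. Abdiel and C. Frohman, \emph{The localized skein algebra is Frobenius}, Algebr. Geom. Topol. 17 (2017).

\bibitem{Ac} A. Acuaviva, V. Makam, H. Nieuwboer, D. P\'erez-Garc\'ia, F. Sittner, M. Walter and F. Witteveen, \emph{The minimal canonical form of a tensor network}, Proceedings of FOCS 2023.

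\bibitem{Ag} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).

\bibitem{Ba} J. W. Barrett, \emph{Skein spaces and spin structures}, Math. Proc. Cambridge Philos. Soc. 126 (1999).

\bibitem{BDKY} G. Belletti, R. Detcherry, E. Kalfagianni and T. Yang, \emph{Growth of quantum $6j$-symbols and applications to the volume conjecture}, J. Differential Geom. 120 (2022).

\bibitem{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology 34 (1995).

\bibitem{BL} F. Bonahon and X. Liu, \emph{Representations of the quantum Teichm\"uller space and invariants of surface diffeomorphisms}, Geom. Topol. 11 (2007).

\bibitem{BW1} F. Bonahon and H. Wong, \emph{Quantum traces for representations of surface groups in $SL_2(\C)$}, Geom. Topol. 15 (2011).

\bibitem{BW2} F. Bonahon and H. Wong, \emph{Representations of the Kauffman bracket skein algebra I: invariants and miraculous cancellations}, Invent. Math. 204 (2016).

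\bibitem{Bo} L. Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009).

\bibitem{Bu} D. Bullock, \emph{Rings of $SL_2(\C)$-characters and the Kauffman bracket skein module}, Comment. Math. Helv. 72 (1997).

\bibitem{CY} Q. Chen and T. Yang, \emph{Volume conjectures for the Reshetikhin--Turaev and the Turaev--Viro invariants}, Quantum Topol. 9 (2018).

\bibitem{DK} R. Detcherry and E. Kalfagianni, \emph{Gromov norm and Turaev--Viro invariants of $3$-manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{DKY} R. Detcherry, E. Kalfagianni and T. Yang, \emph{Turaev--Viro invariants, colored Jones polynomials, and volume}, Quantum Topol. 9 (2018).

\bibitem{FFW} F. Fournier-Facio and R. Willett, \emph{The Local Lifting Property, Property FD, and stability of approximate representations}, arXiv:2603.18456.

\bibitem{FW} C. Franks and M. Walter, \emph{Minimal length in an orbit closure as a semiclassical limit}, Transform. Groups; arXiv:2004.14872.

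\bibitem{FrK} I. Frenkel and M. Khovanov, \emph{Canonical bases in tensor products and graphical calculus for $U_q(\mathfrak{sl}_2)$}, Duke Math. J. 87 (1997).

\bibitem{FK} S. Friedl and T. Kitayama, \emph{The virtual fibering theorem for $3$-manifolds}, Enseign. Math. 60 (2014).

\bibitem{FKL1} C. Frohman, J. Kania-Bartoszy\'nska and T. T. Q. L\^e, \emph{Unicity for representations of the Kauffman bracket skein algebra}, Invent. Math. 215 (2019).

\bibitem{FKL2} C. Frohman, J. Kania-Bartoszy\'nska and T. T. Q. L\^e, \emph{Dimension and trace of the Kauffman bracket skein algebra}, Trans. Amer. Math. Soc. Ser. B 8 (2021).

\bibitem{FKP} D. Futer, E. Kalfagianni and J. Purcell, \emph{Dehn filling, volume, and the Jones polynomial}, J. Differential Geom. 78 (2008).

\bibitem{Ga} D. Gabai, \emph{Foliations and the topology of $3$-manifolds}, J. Differential Geom. 18 (1983).

\bibitem{GL} S. Garoufalidis and T. T. Q. L\^e, \emph{Asymptotics of the colored Jones function of a knot}, Geom. Topol. 15 (2011).

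\bibitem{He} J. Hempel, \emph{Residual finiteness for $3$-manifolds}, in: Combinatorial group theory and topology, Ann. of Math. Stud. 111, 1987.

\bibitem{KMW} E. Kalfagianni, S. Marasinghe and K. H. Wong, \emph{Asymptotics of Turaev--Viro invariants and $PSL_2(\C)$-representation volumes}, arXiv:2612.03121.

\bibitem{Ka} R. Kashaev, \emph{The hyperbolic volume of knots from the quantum dilogarithm}, Lett. Math. Phys. 39 (1997).

\bibitem{KN} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, in: Algebraic geometry, Lecture Notes in Math. 732, 1979.

\bibitem{La} M. Lackenby, \emph{Exceptional surgery curves in triangulated $3$-manifolds}, Pacific J. Math. 210 (2003).

\bibitem{Li} P. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. 5 (1993).

\bibitem{LP} C. L\"oh and C. Pagliantini, \emph{Integral foliated simplicial volume of hyperbolic $3$-manifolds}, Groups Geom. Dyn. 10 (2016).

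\bibitem{Ma} S. Matveev, \emph{Algorithmic topology and classification of $3$-manifolds}, Springer, 2003.

\bibitem{MWYY} Y. Meng, B. Wu, T. Yang and Y. Yang, \emph{On the volume conjectures for Dehn-filled $3$-manifolds along fundamental shadow link complements with big volume}, arXiv:2611.08517.

\bibitem{MWY} Y. Meng, B. Wu and Y. Yang, \emph{On the Chen--Yang volume conjecture for one-edge $3$-manifolds with geodesic boundary}, arXiv:2611.39989.

\bibitem{MM} H. Murakami and J. Murakami, \emph{The colored Jones polynomials and the simplicial volume of a knot}, Acta Math. 186 (2001).

\bibitem{Oh} T. Ohtsuki, \emph{On the asymptotic expansion of the Kashaev invariant of the $5_2$ knot}, Quantum Topol. 7 (2016).

\bibitem{PS} J. Przytycki and A. Sikora, \emph{On skein algebras and $Sl_2(\C)$-character varieties}, Topology 39 (2000).

\bibitem{RY} J. Roger and T. Yang, \emph{The skein algebra of arcs and links and the decorated Teichm\"uller space}, J. Differential Geom. 96 (2014).

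\bibitem{Sc} M. Scharlemann, \emph{Sutured manifolds and generalized Thurston norms}, J. Differential Geom. 29 (1989).

\bibitem{Sh} C. Shen, \emph{The Chen--Yang volume conjecture for long integral fillings of fundamental shadow links}, arXiv:2609.11839.

\bibitem{TV} V. Turaev and O. Viro, \emph{State sum invariants of $3$-manifolds and quantum $6j$-symbols}, Topology 31 (1992).

\end{thebibliography}

\end{document}
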